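# Polynomial Hardness of Non-Linear Index Coding via Syndrome Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract**

In *index coding*, a single broadcast has to serve $N$ receivers, each of which wants one bit and already holds the bits of its neighbors in a graph $G$. The shortest *linear* code has length equal to the *minrank* of $G$, and non-linear codes can be far shorter. The best known approximation factor for the optimal length is $O(N/\log^2 N)$, while NP-hardness was known only for constant factors.

We prove that the optimal length of a general, possibly non-linear, index code is NP-hard to approximate to within $N^\delta$, for an absolute constant $\delta>0$. In fact, it is NP-hard to distinguish graphs that have a linear code of length $k$ from graphs for which every code needs $N^\delta k$ bits, even if it only has to succeed with probability $2/3$ on a random input and a random receiver.

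The proof is a deterministic reduction from syndrome decoding that loses only a constant factor. Its main component is an information-theoretic lower bound for a family of graphs built from Nisan–Wigderson designs. The same bound gives a polynomial gap between the optimal length for single bits and the optimal rate for long blocks.

# 1 Introduction

An instance of the *index coding* problem is an undirected graph $G$ on $N$ vertices. A sender holds a bit $x_v$ for every vertex $v$. The receiver at $v$ wants $x_v$ and knows the bits of its neighbors. The sender broadcasts one message, from which all the receivers must recover their bits. The minimum length of this message is denoted by $\beta_1(G)$. It is $1$ for a complete graph and $N$ for a graph without edges.

The problem was introduced by Birk and Kol [6] and is a basic special case of network coding (see [1]). Bar-Yossef, Birk, Jayram and Kol [3] showed that if the encoding must be linear over $\mathbb F_2$, then the optimal length is $\mathrm{minrk}_2(G)$, the minrank parameter of Haemers [13]. Both quantities lie between the independence number and the clique cover number.

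**Theorem 1.1** ([13, 3]). *Every graph $G$ satisfies $\alpha(G)\le\beta_1(G)\le\mathrm{minrk}_2(G)\le\chi(\overline G)$.*

Linearity is a serious restriction. Lubetzky and Stav [16] constructed graphs with $\beta_1(G)\le N^\varepsilon$ and $\mathrm{minrk}_2(G)\ge N^{1-\varepsilon}$. Hence lower bounds for linear codes do not carry over to general ones.

This work asks whether a good index code can be found efficiently when one exists. We first describe what is known about this question and about the problem from which we reduce.

**The Complexity of Index Coding.** Chlamtáč and Haviv [11] used semidefinite programming to find, for graphs of constant minrank $k$, linear codes of length $\widetilde O(N^{f(k)})$ with $f(k)<1$. They asked about extensions to non-linear codes. For arbitrary graphs, the best known approximation factor is $O(N/\log^2N)$ [8, 10].

On the hardness side, Peeters [19] proved that computing the minrank is NP-hard. Chawin and Haviv [9] extended this to approximation within any constant, and asked whether hardness comparable to that of the chromatic number holds. See [20] for a recent account. For non-linear codes, Langberg and Sprintson [15] derived constant-factor hardness from the conjectured hardness of coloring 3-colorable graphs with a constant number of colors. A proof of that conjecture has recently appeared [12].

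The argument of [15] bounds $\beta_1(G)$ from below in terms of $\chi(\overline G)$. No such bound can exceed $O(\log N)$, because there are graphs with minrank $k$ and $\chi(\overline G)\ge2^{k/2}$ [11]. Polynomial hardness therefore needs a different way to control non-linear codes.

**Syndrome Decoding.** For a solvable system $Hx=b$ over $\mathbb F_2$ in $m$ variables, let $w(H,b)$ be the minimum Hamming weight of a solution. Computing $w(H,b)$ is the *syndrome decoding* problem, which is the nearest codeword problem in parity-check form. Its inapproximability goes back to Arora, Babai, Stern and Sweedyk [2]. Following the polynomial hardness result of [18] for the closest vector problem, Song [22] proved that syndrome decoding is NP-hard to approximate to within $m^{1-\varepsilon}$.

## 1.1 Our Contribution

### 1.1.1 Hardness of General Index Coding

Our lower bounds hold for a very permissive notion of a code. Let $\iota(G)$ be the least amount of information that a randomized broadcast must reveal about a uniform input, so that a random receiver decodes correctly with probability $2/3$ (Definition 2.1). In particular, $\iota(G)\le\beta_1(G)$.

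**Theorem 1.2.** *There is a constant $\delta>0$ for which it is NP-hard, under deterministic reductions, to decide whether a given $N$ vertex graph $G$ and a positive integer $k$ satisfy*
$$\mathrm{minrk}_2(G)\le k\qquad\text{or}\qquad\iota(G)\ge N^\delta k.$$

Thus every parameter between $\iota$ and $\mathrm{minrk}_2$ is hard to approximate to within a polynomial factor. In the next statement, $\beta_t(G)$ is the optimal length when each receiver wants a block of $t$ bits.

**Corollary 1.3.** *Let $\delta$ be as in Theorem 1.2.*

1. *For every block length $t=t(N)\le N^{\delta/2}$, it is NP-hard to approximate $\beta_t(G)/t$ to within any factor smaller than $N^{\delta/2}$.*
2. *Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial time algorithm, given $G$ and $k$ with $\mathrm{minrk}_2(G)\le k$, finds encoding and decoding circuits for an index code of length less than $N^\delta k$.*

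Theorem 1.2 follows from a reduction that determines the optimal length up to a constant factor.

**Theorem 1.4.** *There is a deterministic polynomial time algorithm that maps a solvable system $Hx=b$ over $\mathbb F_2$, with $m$ variables and $b\ne0$, to a graph $G$ on $\mathrm{poly}(m)$ vertices and a positive integer $\lambda$, such that*
$$\frac{\lambda}{300}\cdot w(H,b)\ \le\ \iota(G)\ \le\ \beta_1(G)\ \le\ \mathrm{minrk}_2(G)\ \le\ 2\lambda\cdot w(H,b).$$

We first rewrite the system with $n$ variables and short equations. Each variable then defines a partition of the vertices into $s$ cells. A solution gives a linear code: for each variable in its support, send the XOR of every cell.

For the lower bound, take an arbitrary broadcast that carries $\ell$ bits of information. We show that once a sparse random set of input bits is revealed, the $n$ cells containing a typical vertex $v$ behave like independent channels, each fed with $x_v$. We may then imagine feeding different bits to different channels. The equations ensure that the receiver cannot tell whether every channel gets $x_v$, or the channels get random shares of $x_v$ in a linear secret sharing scheme. The total strength of the channels is $O(\ell/s)$. Finally, channels whose total strength is much smaller than the weight of every solution cannot reveal the secret.

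Several ideas are borrowed. The partitions come from the designs of Nisan and Wigderson [17], and we use their device of fixing a seed outside one set. The closest reduction that we know of is Hirahara's [14], which combines these designs with secret sharing to prove hardness of learning programs. Conditioning until a potential stops growing is familiar from correlation rounding [21]. Our use of Hellinger distance follows [4], and the last step is a leakage-resilience statement in the spirit of [5].

### 1.1.2 Single Bits versus Long Blocks

The *broadcast rate* of $G$ is $\beta(G)=\inf_t\beta_t(G)/t$. Alon et al. [1] showed that long blocks can help. In a model where several receivers may want the same bit, they gave instances with $\beta=2$ and with $\beta_1$ logarithmic in the number of bits. We obtain a polynomial gap, already for undirected graphs.

**Theorem 1.5.** *There are a constant $\delta'>0$ and an explicit infinite family of graphs in which every $N$ vertex member satisfies $\beta_1(G)\ge N^{\delta'}\beta(G)$.*

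## 1.2 Outline

Section 2 collects definitions and tools. Section 3 constructs the graphs and their linear codes. Section 4 proves the lower bound for general codes. Section 5 derives the results stated above, and Section 6 discusses what remains open.

# 2 Preliminaries

Logarithms are in base 2, and all random variables have finite range. We write $\mathbf 1_T$ for the indicator vector of a set $T$, and $\mathbf 0,\mathbf 1$ for the constant vectors.

## 2.1 Index Coding

Let $G=(V,E)$ be a graph, and let $\Gamma(v)$ be the set of neighbors of $v$. An index code of block length $t$ and length $\ell$ encodes every $x\in(\mathbb F_2^t)^V$ by $\ell$ bits, in such a way that each $x_v$ is a function of the encoding and of $x|_{\Gamma(v)}$. The least possible $\ell$ is $\beta_t(G)$. Fixing all but one bit of every block gives $\beta_1(G)\le\beta_t(G)$, and repeating a code gives $\beta_t(G)\le t\beta_1(G)$.

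The parameter $\mathrm{minrk}_2(G)$ is the least rank of a $V\times V$ matrix over $\mathbb F_2$ with unit diagonal that vanishes on all pairs of distinct non-adjacent vertices. It equals the least length of a linear code with $t=1$ [3].

**Definition 2.1.** *Let $X$ be uniform in $\mathbb F_2^V$. A* weak code *for $G$ is a random variable $M$, jointly distributed with $X$, for which there are functions $f_v$ satisfying*
$$\frac1{|V|}\sum_{v\in V}\Pr\big[f_v(M,X_{\Gamma(v)})=X_v\big]\ge\frac23.$$
*We denote by $\iota(G)$ the infimum of $I(M;X)$ over all weak codes.*

## 2.2 Syndrome Decoding

We use the following case of Song's theorem. Any fixed positive exponent would serve equally well.

**Theorem 2.2** ([22]). *Given a system $Hx=b$ over $\mathbb F_2$ in $m$ variables and a positive integer $w_0$, it is NP-hard, under deterministic reductions, to decide whether some solution has weight at most $w_0$ or every solution has weight greater than $\sqrt m\cdot w_0$.*

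## 2.3 Information on Subsets

Let $X$ be uniform in $\mathbb F_2^V$, let $M$ be jointly distributed with $X$, and put $\ell=I(M;X)$. For sets $A,Z\subseteq V$, not necessarily disjoint, define
$$\mu(A\mid Z)=I(M;X_A\mid X_Z)=|A\setminus Z|-\mathrm H(X_{A\setminus Z}\mid M,X_Z).$$
For a single vertex we omit the braces. We have $0\le\mu(A\mid Z)\le\ell$, and the chain rule reads
$$\mu(A\cup A'\mid Z)=\mu(A\mid Z)+\mu(A'\mid Z\cup A).$$

**Lemma 2.3.**

1. *If $Z\subseteq Z'$ and $A$ is disjoint from $Z'\setminus Z$, then $\mu(A\mid Z)\le\mu(A\mid Z')$.*
2. *If $A$ is a random subset of a fixed set $F$ and contains each element with probability at most $p$, then $\mathbb E_A\,\mu(A\mid Z)\le p\cdot\mu(F\mid Z)\le p\ell$.*
3. *If $A_1,\dots,A_r$ are pairwise disjoint, then $\sum_j\mu(A_j\mid Z)\le\ell$.*

**Proof:** Item 1 holds because conditioning does not increase entropy. Item 2 is a form of Shearer's inequality. Order $F$, and use the chain rule and Item 1 to get
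$$\mu(A\mid Z)=\sum_{u\in A}\mu(u\mid Z\cup A_{<u})\le\sum_{u\in A}\mu(u\mid Z\cup F_{<u}).$$
Now take expectations. Item 3 is Item 2 applied to a uniformly chosen $A_j$. ∎

## 2.4 Hellinger Distance

The Hellinger distance is defined by $h(P,Q)^2=1-\sum_a\sqrt{P(a)Q(a)}$. We write $d_{\rm TV}$ for total variation distance and $\mathrm{KL}$ for relative entropy. The following facts are standard (see, e.g., [4]).

**Lemma 2.4.**

1. *The function $h$ is a metric, and it does not increase when the same randomized map is applied to both distributions.*
2. *$d_{\rm TV}(P,Q)\le\sqrt2\,h(P,Q)$ and $h(P,Q)^2\le\mathrm{KL}(P\|Q)$.*
3. *If $\xi$ is a uniform bit and $P^a$ is the law of $Y$ given $\xi=a$, then $h(P^0,P^1)^2\le I(\xi;Y)$.*

# 3 The Graph Family $G(H,b)$

Fix a solvable system $Hx=b$ with $m$ variables and $b\ne0$, and write $w=w(H,b)\ge1$. By Gaussian elimination we may assume that the rows of $H$ are linearly independent, so there are at most $m$ of them.

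## 3.1 A System of Short Equations

Add a variable $x_0$ and pass to the homogeneous system $Hx+bx_0=0$. As long as some equation has more than three variables, replace two of them by a new *auxiliary* variable, and add an equation saying that it equals their sum. This creates at most $m^2$ auxiliary variables. The solutions with $x_0=1$ correspond bijectively to the solutions of $Hx=b$.

Next, replace every variable by a *class* of copies. Take five copies of $x_0$, four copies of each auxiliary variable, and $R$ copies of each original variable. Here $R$ is the least even integer that is at least $\max(4m^2+5,n_0)$, where $n_0$ is the absolute constant of Theorem 4.1. Identify the set of all copies with $[n]$, so that $n_0\le n=O(m^3)$.

For $\sigma\in\mathbb F_2^n$, let $\pi(\sigma)$ be the vector of its parities on the classes. Let $\mathcal T$ be the family of all $T\subseteq[n]$ of size two or three for which $\pi(\mathbf 1_T)$ is either zero or the coefficient vector of one of the equations. Put
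$$\mathcal D=\mathrm{span}\{\mathbf 1_T\mid T\in\mathcal T\},$$
and let $\omega$ be the least weight of an odd-weight vector in $\mathcal D^\perp$.

**Claim 3.1.** $Rw\le\omega\le2Rw$.

**Proof:** The family $\mathcal T$ contains all pairs inside a class. Also, every equation is $\pi(\mathbf 1_T)$ for some $T\in\mathcal T$: take one copy of each of its variables, or three copies if it has a single variable. Hence $\mathcal D^\perp$ consists of the vectors that are constant on the classes and whose values solve the equations.

Such a vector has odd weight exactly when $x_0=1$, since only the class of $x_0$ has odd size. That class and the auxiliary classes contain at most $R$ copies in total. So $Rw\le\omega\le Rw+R$. ∎

A *flip* replaces $\sigma$ by $\sigma+\mathbf 1_T$, where $T\in\mathcal T$ and $\sigma$ is **constant** on $T$. The copies allow flips to simulate arbitrary additions.

**Lemma 3.2.** *Any two vectors in the same coset of $\mathcal D$ are connected by at most $3n$ flips.*

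**Proof:** Flips are reversible. Call a vector *reduced* if it has at most one 1 in each class. By flipping pairs of ones inside classes, we make both vectors reduced using at most $n$ flips in total.

There are at most $n/4$ classes, so the two parity vectors differ by a sum of at most $n/4$ equations. A reduced vector has at least three zeros in each class. We can therefore add any equation to its parity vector by flipping a set of zeros, and then make it reduced again with at most three further flips. After at most $n$ such flips, the two vectors are reduced and have the same parities.

If in some class one vector has its 1 at $i$ and the other at $j\ne i$, choose a third copy $l$ in that class. In the first vector, flip $\{j,l\}$ and then $\{i,l\}$. Over all classes this takes at most $n/2$ flips. ∎

## 3.2 The Graph

Put
$$L=\lceil21\log n\rceil,\qquad s=2^{4L},\qquad\rho=n2^{-L}\le n^{-20}.$$
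Greedily choose words $c_1,\dots,c_n\in[256]^{4L}$, every two of which agree in fewer than $L$ positions. Each chosen word excludes at most a $2^{4L}\cdot256^{-L}=2^{-4L}$ fraction of all words, so the process succeeds in time $\mathrm{poly}(n)$.

Let $\Omega=[4L]\times[256]$, let $S_i=\{(l,c_i(l))\mid l\in[4L]\}$, and write $S_T=\bigcup_{i\in T}S_i$. Then $|S_i|=4L$, and
$$|S_j\setminus S_T|\ge L\qquad\text{whenever }|T|\le3\text{ and }j\notin T.\tag{1}$$

**Definition 3.3.** *The vertex set of $G=G(H,b)$ is $V=\{0,1\}^\Omega$. For $u,v\in V$ let*
$$\mathrm{Ag}(u,v)=\{i\in[n]\mid u|_{S_i}=v|_{S_i}\}.$$
*Distinct vertices $u$ and $v$ are non-adjacent if and only if $\mathrm{Ag}(u,v)\in\mathcal T\cup\{\emptyset\}$.*

The graph is undirected, has $N=2^{1024L}=\mathrm{poly}(m)$ vertices, and can be constructed in polynomial time. For each $i$, the sets
$$B_i(v)=\{u\in V\mid u|_{S_i}=v|_{S_i}\}$$
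partition $V$ into $s$ equal parts, which we call the *$i$-cells*.

## 3.3 Linear Codes for $G(H,b)$

We state the upper bound for every block length, since it is used twice.

**Lemma 3.4.** *Let $\Lambda_1,\dots,\Lambda_n$ be $t\times t$ matrices over $\mathbb F_2$ such that $\sum_{i=1}^n\Lambda_i=I$ and $\sum_{i\in T}\Lambda_i=0$ for all $T\in\mathcal T$. Then $G$ has a linear index code of block length $t$ and length $s\sum_i\mathrm{rank}(\Lambda_i)$.*

**Proof:** For each $i$ and each $i$-cell $B$, send $\Lambda_i\sum_{u\in B}x_u$. This takes $\mathrm{rank}(\Lambda_i)$ bits. The receiver at $v$ computes
$$\sum_{i=1}^n\Lambda_i\sum_{u\in B_i(v)}x_u=\sum_{u\in V}\Big(\sum_{i\in\mathrm{Ag}(u,v)}\Lambda_i\Big)x_u.$$
The coefficient of $x_v$ is $I$, and the coefficient of every other non-neighbor is zero. The receiver knows the remaining terms and subtracts them. ∎

Taking $t=1$ and a vector of odd weight $\omega$ in $\mathcal D^\perp$ gives the following.

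**Corollary 3.5.** $\mathrm{minrk}_2(G)\le s\omega$.

# 4 A Lower Bound for General Index Codes

We now show that Corollary 3.5 is tight up to a constant factor, even for weak codes.

**Theorem 4.1.** *There is an absolute constant $n_0$ such that $\iota(G)\ge s\omega/300$ whenever $n\ge n_0$.*

Fix a weak code $M$, let $\ell$ and $\mu$ be as in Section 2.3, and put $D=\ell/s$. We have to prove $D\ge\omega/300$. Since $\omega\le n$, we may assume that $D\le n$. All implicit constants below are absolute.

For a vertex $v$ define the following sets. We omit $v$ from the notation when it is clear.

- $B=\bigcup_iB_i(v)$ is the union of the cells containing $v$. Note that $\Gamma(v)\subseteq B\setminus\{v\}$.
- $Y=\{u\mid|\mathrm{Ag}(u,v)|\ge2\}$ is their *shared* part, and $Y_i=Y\cap B_i$. Note that $v\in Y_i$.
- $P_i=B_i\setminus Y$ is the *private* part of the $i$th cell. The sets $Y,P_1,\dots,P_n$ partition $B$.

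## 4.1 Decoupling the Cells

For $Z\subseteq V$ define
$$\Delta(Z,v)=\mu(B\mid Z)-\sum_{i=1}^n\mu(P_i\mid Z\cup Y_i).$$
Writing $P_{<i}=\bigcup_{j<i}P_j$, the chain rule gives
$$\mu(B\mid Z)=\mu(Y\mid Z)+\sum_{i=1}^n\mu(P_i\mid Z\cup Y\cup P_{<i}).\tag{2}$$
Hence $\Delta\ge0$ by Lemma 2.3(1). As Section 4.2 shows, $\Delta$ measures how far the cells are from acting independently once $X_Z$ is revealed.

**Lemma 4.2.** *There is a random set $Z$ such that, for an independent uniform vertex $v$,*
$$\Pr[v\in Z]\le n^{-10}\qquad\text{and}\qquad\mathbb E\,\Delta(Z,v)\le2n^{-7}.$$

**Proof:** Define
$$C_i(v)=\{u\mid u\text{ agrees with }v\text{ on }S_j\setminus S_i\text{ for some }j\ne i\}.$$
This set contains $B_j$ for every $j\ne i$. Hence it contains $Y$ and every $P_j$ with $j\ne i$. Moreover, $B_i\cap C_i=Y_i$.

The set $C_i(v)$ depends only on the coordinates of $v$ outside $S_i$, so it is independent of $B_i(v)$ when $v$ is uniform. By (1), every fixed vertex $u$ satisfies
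$$\Pr_v[u\in B_i]=\frac1s,\quad\Pr_v[u\in C_i]\le\rho,\quad\Pr_v[u\in Y_i]\le\frac\rho s,\quad\Pr_v[u\in Y]\le\frac{n\rho}s.\tag{3}$$

For a fixed set $Z$ put
$$g_i(Z)=\mathbb E_v\,\mu(B_i(v)\mid Z),\qquad e(Z)=\sum_{i=1}^n\Big(\mathbb E_v\,g_i(Z\cup C_i(v))-g_i(Z)\Big).$$
By Lemma 2.3(2), $0\le g_i(Z)\le D$.

We first bound $\Delta$ in terms of $e$. Lemma 2.3(1) gives
$$\mu(P_i\mid Z\cup Y\cup P_{<i})\le\mu(P_i\mid Z\cup C_i)=\mu(B_i\mid Z\cup C_i).$$
Since $B_i$ and $C_i$ are independent, the right-hand side has expectation $\mathbb E_v\,g_i(Z\cup C_i(v))$. Also,
$$\mu(P_i\mid Z\cup Y_i)=\mu(B_i\mid Z)-\mu(Y_i\mid Z).$$
By (3) and Lemma 2.3(2), both $\mu(Y\mid Z)$ and $\sum_i\mu(Y_i\mid Z)$ have expectation at most $n\rho D$. Together with (2), this gives
$$\mathbb E_v\,\Delta(Z,v)\le e(Z)+2n\rho D.\tag{4}$$

Next we show that each $g_j$ is almost monotone. For any sets $A,C$, the chain rule and Lemma 2.3(1) give
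$$\mu(A\mid Z)\le\mu(A\cap C\mid Z)+\mu(A\mid Z\cup C).$$
Take $A=B_j(v')$ and $C=C_i(v)$ for independent uniform $v,v'$. Each vertex lies in $A\cap C$ with probability at most $\rho/s$. Therefore, for all $i$ and $j$,
$$\mathbb E_v\,g_j(Z\cup C_i(v))\ge g_j(Z)-\rho D.$$
Let $g=\sum_jg_j$, and use the last inequality for all $j\ne i$. For uniform $i$ and $v$ we obtain
$$\mathbb E_{i,v}\,g(Z\cup C_i(v))-g(Z)\ge\frac{e(Z)}n-n\rho D.\tag{5}$$

Start with $Z_0=\emptyset$, and obtain $Z_{r+1}$ from $Z_r$ by adding $C_i(v)$ for a fresh uniform pair $(i,v)$. Put $J=n^{10}$ and sum (5) over $r<J$. Since $0\le g\le nD$, some $r<J$ satisfies
$$\mathbb E\,e(Z_r)\le n^2D\,(1/J+\rho).$$
Let $Z=Z_r$. By (3), every vertex lies in $Z$ with probability at most $J\rho\le n^{-10}$. By (4) and $D\le n$, we have $\mathbb E\,\Delta\le n^{-7}+n^{-17}+2n^{-18}\le2n^{-7}$. ∎

From now on, $(Z,v)$ is distributed as in Lemma 4.2. We write $\mathbb E'$ for an expectation over $(Z,v)$ in which the integrand is taken to be zero when $v\in Z$.

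## 4.2 Hybrid Distributions

Fix $Z$ and $v\notin Z$, and put
$$W=(M,X_Z),\quad y=X_{Y\setminus(Z\cup\{v\})},\quad y_i=X_{Y_i\setminus(Z\cup\{v\})},\quad z_i=X_{P_i\setminus Z}.$$
For $a\in\mathbb F_2$, let $\mathcal P^a$ be the law of $(W,y,z_1,\dots,z_n)$ given $X_v=a$. Let $K_i^a(\cdot\mid W,y_i)$ be the law of $z_i$ given $W$, $y_i$ and $X_v=a$. It is chosen arbitrarily when the conditioning event has probability zero.

For $\sigma\in\mathbb F_2^n$, define a *hybrid* distribution $\mathcal Q^\sigma$ on the same tuples as follows.

1. Draw $W$ from its true marginal distribution.
2. Draw $y$ uniformly and independently of $W$.
3. Draw $z_1,\dots,z_n$ independently, with $z_i\sim K_i^{\sigma_i}(\cdot\mid W,y_i)$.

Thus the $i$th cell acts as if $X_v$ were $\sigma_i$. For $A\subseteq B\setminus\{v\}$, we write $\mathcal Q^\sigma[A]$ and $\mathcal P^a[A]$ for the marginals on $W$ together with the bits indexed by $A\setminus Z$.

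**Lemma 4.3.** *We have $h(\mathcal P^0,\mathcal Q^{\mathbf 0})+h(\mathcal P^1,\mathcal Q^{\mathbf 1})\le2\sqrt\Delta$. Consequently, for every $A\subseteq B\setminus\{v\}$,*
$$h(\mathcal Q^{\mathbf 0}[A],\mathcal Q^{\mathbf 1}[A])\le\sqrt{\mu(v\mid Z\cup A)}+2\sqrt\Delta.$$

**Proof:** Compare the true law of $(X_v,W,y,z_1,\dots,z_n)$ with the law obtained by drawing a uniform bit $a$ and then a sample of $\mathcal Q^{a\mathbf 1}$. The relative entropy of the first with respect to the second is
$$-\mathrm H(X_{B\setminus Z}\mid W)+|Y\setminus Z|+\sum_i\mathrm H(z_i\mid W,y_i,X_v).$$
Here $\mathrm H(X_{B\setminus Z}\mid W)=|B\setminus Z|-\mu(B\mid Z)$, and $\mathrm H(z_i\mid W,y_i,X_v)=|P_i\setminus Z|-\mu(P_i\mid Z\cup Y_i)$. So the relative entropy equals $\Delta$.

The first bit is uniform under both laws, and hence
$$\mathrm{KL}(\mathcal P^0\|\mathcal Q^{\mathbf 0})+\mathrm{KL}(\mathcal P^1\|\mathcal Q^{\mathbf 1})=2\Delta.$$
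The first claim follows from Lemma 2.4(2) and Cauchy–Schwarz. For the second, Lemma 2.4(3) gives
$$h(\mathcal P^0[A],\mathcal P^1[A])^2\le I(X_v;W,X_A)=\mu(v\mid Z\cup A),$$
and we apply Lemma 2.4(1). ∎

The next lemma uses the non-edges defined by $\mathcal T$. It says that the receiver hardly notices a flip.

**Lemma 4.4.** *If $\sigma'$ is obtained from $\sigma$ by one flip, then*
$$\mathbb E'\,h\big(\mathcal Q^\sigma[\Gamma(v)],\mathcal Q^{\sigma'}[\Gamma(v)]\big)=O(n^{-7/2}).$$

**Proof:** Let $T\in\mathcal T$ be the flipped set. We may assume that $\sigma$ is 0 on $T$ and $\sigma'$ is 1 on $T$. Put
$$B_T=\bigcup_{i\in T}B_i,\quad F=\bigcap_{i\in T}B_i,\quad U=\{u\mid\mathrm{Ag}(u,v)=T\},\quad A=B_T\setminus(U\cup\{v\}).$$
Then $U\subseteq F\subseteq Y$ and $v\in F\setminus U$. The set $U$ is disjoint from $\Gamma(v)$, and from $B_j$ for all $j\notin T$.

The marginal of a hybrid on $A$ depends only on its entries in $T$. Thus $\mathcal Q^\sigma[A]=\mathcal Q^{\mathbf 0}[A]$ and $\mathcal Q^{\sigma'}[A]=\mathcal Q^{\mathbf 1}[A]$.

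A sample of either marginal can be extended to $B\setminus(U\cup\{v\})$ as follows. Draw the bits of $y$ outside $B_T$ uniformly, and then draw $z_j\sim K_j^{\sigma_j}(\cdot\mid W,y_j)$ for $j\notin T$. This does not require the bits of $U$, because they do not appear in these $y_j$. It is the same randomized map for $\sigma$ and $\sigma'$, and the extended sample covers $\Gamma(v)$. By Lemmas 2.4(1) and 4.3, the distance in the statement is therefore at most
$$\sqrt{\mu(v\mid Z\cup A)}+2\sqrt\Delta.\tag{6}$$

Since $A=(B_T\setminus F)\cup(F\setminus(U\cup\{v\}))$, the chain rule gives
$$\mu(v\mid Z\cup A)\le\mu\big(F\setminus U\mid Z\cup(B_T\setminus F)\big).$$
Fix $Z$ and $v|_{S_T}$. This fixes $B_T$ and $F$. A vertex of $F$ lies outside $U$ only if it agrees with $v$ on $S_j\setminus S_T$ for some $j\notin T$. By (1), this has probability at most $\rho$ over the remaining coordinates of $v$. By Lemma 2.3(2) and the chain rule, the conditional expectation of the right-hand side is at most
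$$\rho\cdot\mu\big(F\mid Z\cup(B_T\setminus F)\big)\le\rho\cdot\mu(B_T\mid Z).$$
Each vertex lies in $B_T$ with probability at most $3/s$. Hence $\mathbb E\,\mu(v\mid Z\cup A)\le3\rho D\le3n^{-19}$. The lemma now follows from (6), Jensen's inequality and Lemma 4.2. ∎

## 4.3 The Total Strength of the Channels

We next show that the cells, taken one at a time, reveal only about $D$ bits on $X_v$ in total.

**Lemma 4.5.** *For every fixed $Z$,*
$$\sum_{i=1}^n\mathbb E_v\,\mu\big(v\mid Z\cup(B_i(v)\setminus\{v\})\big)\le D+n\rho.$$

**Proof:** Fix $r\in V$. Let $V_i$ be the set of the $s$ vertices that agree with $r$ outside $S_i$, and let $V^*=\bigcup_iV_i$. Call a pair $(i,u)$ with $u\in V_i$ *good* if, for every $j\ne i$, the vertex $u$ differs from $r$ somewhere in $S_i\setminus S_j$.

If $(i,u)$ is good, then $B_i(u)$ is disjoint from $V_j$ for all $j\ne i$, and it meets $V_i$ only in $u$. So distinct good pairs have distinct vertices, and $B_i(u)\setminus\{u\}\subseteq V\setminus V^*$. Items 1 and 3 of Lemma 2.3 give
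$$\sum_{(i,u)\text{ good}}\mu\big(u\mid Z\cup(B_i(u)\setminus\{u\})\big)\le\sum_{u\in V^*}\mu\big(u\mid Z\cup(V\setminus V^*)\big)\le\ell.$$

Now average over a uniform $r$ and divide by $s$. For each $i$, a uniform member $u$ of $V_i$ is then uniform in $V$. By (1), the pair $(i,u)$ fails to be good with probability at most $\rho$. Each omitted term is at most 1, so restoring these terms adds at most $n\rho$. ∎

The final ingredient is that weak channels cannot distinguish the cosets $\mathcal D$ and $\mathbf 1+\mathcal D$.

**Lemma 4.6.** *For $i\in[n]$, let $K_i^0,K_i^1$ be distributions on a finite set. For $a\in\mathbb F_2$, let $\overline K^a$ be the average of $\bigotimes_iK_i^{\sigma_i}$ over $\sigma\in a\mathbf 1+\mathcal D$. Then*
$$d_{\rm TV}(\overline K^0,\overline K^1)\le4\tau,\qquad\text{where }\ \tau^2=\frac1\omega\sum_{i=1}^nh(K_i^0,K_i^1)^2.$$

**Proof:** View $\sqrt{K_i^a}$ as a real unit vector, and write $\sqrt{K_i^a}=\phi_{i,0}+(-1)^a\phi_{i,1}$. The vectors $\phi_{i,0}$ and $\phi_{i,1}$ are orthogonal, their squared norms sum to 1, and $\|\phi_{i,1}\|^2=h(K_i^0,K_i^1)^2/2$. Therefore
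$$\psi_\sigma:=\bigotimes_i\sqrt{K_i^{\sigma_i}}=\sum_{p\in\mathbb F_2^n}(-1)^{\langle p,\sigma\rangle}\phi_p,\qquad\text{where }\phi_p=\bigotimes_i\phi_{i,p_i}.$$
The vectors $\phi_p$ are pairwise orthogonal. Their squared norms form a probability distribution, under which the expected Hamming weight of $p$ is $\omega\tau^2/2$.

Let $\psi'_\sigma$ be the part of the sum in which $p$ has weight less than $\omega/2$. Then $\|\psi'_\sigma\|\le1$, and Markov's inequality gives $\|\psi_\sigma-\psi'_\sigma\|\le\tau$.

Let $\Pi$ be the coordinate projection onto some event. The probability of this event under $\bigotimes_iK_i^{\sigma_i}$ is $\|\Pi\psi_\sigma\|^2$, which is within $2\tau$ of $\|\Pi\psi'_\sigma\|^2$. As a function of $\sigma$, the latter is a linear combination of characters $(-1)^{\langle p,\sigma\rangle}$ with $p$ of weight less than $\omega$.

Each such character has the same average on both cosets. If $p\notin\mathcal D^\perp$, both averages are 0. If $p\in\mathcal D^\perp$, then $p$ has even weight by the definition of $\omega$, and both averages are 1. So the probabilities of the event under $\overline K^0$ and $\overline K^1$ differ by at most $4\tau$. ∎

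## 4.4 Proof of Theorem 4.1

If $v\notin Z$, then the input of the decoder $f_v$ is determined by $W$ and the bits of $\Gamma(v)\setminus Z$. Its success probability is therefore at most $\frac12+\frac12d_{\rm TV}(\mathcal P^0[\Gamma(v)],\mathcal P^1[\Gamma(v)])$. Since $M$ is a weak code and $\Pr[v\in Z]\le n^{-10}$,
$$\frac13\le n^{-10}+\mathbb E'\,d_{\rm TV}\big(\mathcal P^0[\Gamma(v)],\mathcal P^1[\Gamma(v)]\big).\tag{7}$$

Let $\overline{\mathcal Q}^a$ be the average of $\mathcal Q^\sigma$ over $\sigma\in a\mathbf 1+\mathcal D$. By Lemma 3.2, each such $\sigma$ is reached from $a\mathbf 1$ by at most $3n$ flips, and these flips do not depend on $(Z,v)$. Apply Lemma 4.4 to each flip, and use Lemmas 4.2 and 4.3 to compare $\mathcal P^a$ with $\mathcal Q^{a\mathbf 1}$. By Lemma 2.4(2) and the convexity of $d_{\rm TV}$,
$$\mathbb E'\,d_{\rm TV}\big(\mathcal P^a[\Gamma(v)],\overline{\mathcal Q}^a[\Gamma(v)]\big)=O(n^{-5/2})\qquad\text{for }a=0,1.\tag{8}$$

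The pair $(W,y)$ has the same law in all hybrids. Averaging under this law and using Lemma 4.3, we get
$$\begin{aligned}
\mathbb E_{W,y}\,h\big(K_i^0(\cdot\mid W,y_i),K_i^1(\cdot\mid W,y_i)\big)^2
&=h\big(\mathcal Q^{\mathbf 0}[B_i\setminus\{v\}],\mathcal Q^{\mathbf 1}[B_i\setminus\{v\}]\big)^2\\
&\le2\mu\big(v\mid Z\cup(B_i\setminus\{v\})\big)+8\Delta.
\end{aligned}$$
Apply Lemma 4.6 for each value of $(W,y)$. Jensen's inequality and Lemmas 4.2 and 4.5 then give
$$\mathbb E'\,d_{\rm TV}(\overline{\mathcal Q}^0,\overline{\mathcal Q}^1)\le4\sqrt{\frac{2D+2n\rho+16n^{-6}}\omega}\le4\sqrt{\frac{2D}\omega}+O(n^{-3}).\tag{9}$$

Combining (7), (8) and (9), we obtain
$$\frac13\le4\sqrt{2D/\omega}+O(n^{-5/2}).$$
Hence $D/\omega\ge\frac1{288}-O(n^{-5/2})$, which is at least $\frac1{300}$ once $n$ exceeds an absolute constant. ∎

# 5 Hardness and Separation Results

## 5.1 Hardness of Approximation

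**Proof of Theorem 1.4:** Output $G=G(H,b)$ and $\lambda=sR$. The bounds follow from Claim 3.1, Corollary 3.5 and Theorem 4.1. ∎

**Proof of Theorem 1.2:** Let $(H,b,w_0)$ be an instance of the problem in Theorem 2.2. If the system is unsolvable, or $b=0$, or $m$ is bounded by a constant, the instance can be decided directly. Otherwise, apply Theorem 1.4 and set $k=2\lambda w_0$.

If $w(H,b)\le w_0$, then $\mathrm{minrk}_2(G)\le k$. If $w(H,b)>\sqrt m\,w_0$, then $\iota(G)\ge\sqrt m\,k/600$. Since $N\le m^c$ for an absolute constant $c$, the theorem holds with $\delta=1/(3c)$. ∎

**Proof of Corollary 1.3:** In the first case of Theorem 1.2 we have $\beta_t(G)/t\le k$. In the second, $\beta_t(G)/t\ge\beta_1(G)/t\ge N^{\delta/2}k$. This proves Item 1.

For Item 2, run the assumed algorithm on $(G,k)$ for its polynomial time bound. Reject unless it returns circuits with encoding length less than $N^\delta k$. Otherwise, test the circuits on a constant number of independent random pairs $(x,v)$, and accept if all tests succeed. A correct code passes every test. If $\iota(G)\ge N^\delta k$, then the circuits do not form a weak code, so each test succeeds with probability less than $2/3$. This decides the problem of Theorem 1.2 with bounded error. ∎

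## 5.2 Proof of Theorem 1.5

We exhibit a system that has no sparse solution, but has a solution by matrices of low rank.

Let $q=2^r$ with $r\ge2$, let $d=q/4$, and let $\theta_1,\dots,\theta_r$ be a basis of $\mathbb F_q$ over $\mathbb F_2$. Let $\mathcal H$ be the space of $d\times d$ Hankel matrices over $\mathbb F_q$. For $\alpha\in\mathbb F_q$ put $E_\alpha=(\alpha^{i+j})_{0\le i,j<d}$, where $0^0=1$. Since $2d-1\le q$, the Vandermonde determinant shows that the $qr$ matrices $\theta_lE_\alpha$ span $\mathcal H$ over $\mathbb F_2$. Let $J\in\mathcal H$ be the invertible matrix with ones on the main antidiagonal and zeros elsewhere.

Consider the vectors $(f(\theta_lE_\alpha))_{\alpha,l}$, where $f:\mathcal H\to\mathbb F_2$ is linear and $f(J)=1$. They form a nonempty affine subspace of $\mathbb F_2^{qr}$ that does not contain zero. Write it as the solution set of a system $Hx=b$, and let $G=G(H,b)$.

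Every solution has the form $x_{\alpha,l}=\mathrm{Tr}(\theta_l\,p(\alpha))$, where $\mathrm{Tr}$ is the trace to $\mathbb F_2$ and $p$ is a nonzero polynomial of degree at most $2d-2<q/2$. Whenever $p(\alpha)\ne0$, some $x_{\alpha,l}$ is nonzero. Hence $w(H,b)\ge q/2$, and Theorem 1.4 gives
$$\beta_1(G)\ge sRq/600.$$

The functionals with $f(J)=1$ span the dual of $\mathcal H$. It follows that the homogeneous system $Hx+bx_0=0$ holds as a matrix identity with $x_0=J$ and $x_{\alpha,l}=\theta_lE_\alpha$. Multiply all these matrices by $J^{-1}$, and view them as $\mathbb F_2$-linear maps of $\mathbb F_q^d\cong\mathbb F_2^t$, where $t=qr/4$. Now $x_0=I$, and each $x_{\alpha,l}$ has rank $r$.

Extend this solution to the auxiliary variables, and give every copy the matrix of its variable. Only the class of $x_0$ has odd size, so the resulting $\Lambda_1,\dots,\Lambda_n$ satisfy the conditions of Lemma 3.4. Their ranks sum to at most $R\cdot qr\cdot r+Rt=Rt(4r+1)$. Therefore
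$$\beta(G)\le sR(4r+1).$$
Thus $\beta_1(G)/\beta(G)=\Omega(q/\log q)$. Since $G$ has $\mathrm{poly}(q)$ vertices, the theorem follows by taking $q$ large. ∎

# 6 Discussion

Theorem 1.2 shows that, unless $\mathrm P=\mathrm{NP}$, the best efficiently achievable approximation factor for index coding is $N^{\Theta(1)}$. Our exponent is very small, and we have not tried to optimize it. Hardness within $N^{1-\varepsilon}$ remains open, for linear and for general codes. It would need a different construction, because our graphs have a linear code of length $s\omega$ and the gap is at most $n$, which is much smaller than $s$.

The threshold $k$ in Theorem 1.2 grows polynomially with $N$. The theorem therefore does not decide whether the polynomial length achieved in [11] is necessary when the minrank is constant.

Finally, our hardness result covers block lengths up to a fixed power of $N$, but not the limiting rate $\beta(G)$, whose complexity was raised by Blasiak, Kleinberg and Lubetzky [7]. Section 5.2 shows that the lower bound of Theorem 1.4 is false for $\beta$. By Lemma 3.4, hardness of $\beta$ on these graphs would require hard instances of syndrome decoding that have no solution by matrices of small total relative rank. It would be interesting to know whether such instances can be constructed.
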